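# Strong additivity and compact orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a converse to Xu's theorem that strong additivity passes to compact orbifolds. A diffeomorphism covariant net on the circle is strongly additive if and only if it is the fixed point net, under a compact Lie group, of a tensor product of $U(1)$-current nets and a completely rational net. For every diffeomorphism covariant net we show that the effective central charge exists, is rational, and determines the vacuum character up to a power of the temperature. Strong additivity holds exactly when it equals the central charge. No finiteness or spectrum condition is assumed.

## §1. Introduction

Let $\mathcal A$ be a conformal net on the circle; in this paper this includes diffeomorphism covariance (cf. §2.1). It is *strongly additive* if $\mathcal A(I)$ is generated by the algebras of the two components of $I$ minus a point. Completely rational nets have this property, and so does the $U(1)$-current net $\mathcal U$. The Virasoro nets with $c>1$ do not [BS].

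Xu proved that the fixed point net of a strongly additive net under a compact group is strongly additive [X, Th. 2.4]. This applies to every net

$$(\mathcal U^{\otimes n}\otimes\mathcal R)^G,\qquad \mathcal R\text{ completely rational},\quad G\text{ compact}.\tag{1}$$

He used it to classify the nets with $c=1$ that satisfy a spectrum condition, and Carpi [C] classified those of compact type. For recent versions for vertex operator algebras see [GR], [CGG]. All nets in these lists have the form (1). The arguments rest on the sectors of the $c=1$ Virasoro net, and to our knowledge no comparable result is known for larger $c$.

Our main result, Theorem 6.2, is that (1) exhausts the strongly additive conformal nets at every central charge, with $G$ a Lie group. Their classification therefore reduces to that of completely rational nets and their symmetries.

The proof goes through a theorem on arbitrary conformal nets. By Theorem 4.4 there is always a rational number $\tilde c\le c$ such that, for small $\beta$,

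$$\beta^{N}e^{\pi^2\tilde c/6\beta}\le \operatorname{Tr}e^{-\beta L_0}\le Ce^{\pi^2\tilde c/6\beta}.\tag{2}$$

By Theorem 4.6, $\mathcal A$ is strongly additive if and only if $\tilde c=c$. In particular strong additivity forces $c$ to be rational.

The idea is as follows. A net that is not rational has a ground state of positive energy density. This state embeds the net in one with an additional $U(1)$ tensor factor. Taking leading terms inside the larger net and repeating the construction gives (2). When $\tilde c=c$, the polynomial factor in (2) forces the new current to generate sectors of finite index. These have trivial monodromy, so Doplicher–Roberts reconstruction adjoins them, as in [X, §4.2.2].

Several ingredients come from elsewhere. The embedding extends the free field constructions of [BS] and [CLTW], and in the KMS case the larger net is the thermal completion used in [CLTW]. Vectors of large weight in $V/C_2(V)$ are also exploited in [DRXZ]. The finite index argument is modelled on the work of Ozawa and Erschler–Ozawa on harmonic cocycles of groups of polynomial growth [O], [EO], with reflection positivity [FILS] in place of the Markov property. We rely on the recent preprints [HT1–4], [DRXZ] and [OA], whose results are stated in §2.

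In §3 we construct the ground state and the embedding. In §4 we prove (2) and the criterion $\tilde c=c$. The finite index result is in §5, and §6 contains the main theorem and its applications.

## §2. Preliminaries

### §2.1 Conformal nets and vertex operator algebras

A *Möbius net* is an irreducible local Möbius covariant net with positive energy (cf. [X, §2.2]). A *conformal net* is a Möbius net covariant under $\mathrm{Diff}(S^1)$. Its algebras can be attached to the intervals of any oriented one-manifold, with reflections acting antilinearly. It is split [MTW], so $\mathcal A(I)$ is the hyperfinite III$_1$ factor. *Subnets* are always assumed to contain the Virasoro subnet.

We write $V=V_{\mathcal A}$ for the finite energy vectors and $\chi_{\mathcal A}(\beta)=\operatorname{Tr}e^{-\beta L_0}$. The letter $C$ denotes constants.

**(F1)** [HT3, Th. A, B], [HT4, Th. B]. $\chi_{\mathcal A}$ is finite, and $V$ is a simple unitary vertex operator algebra whose smeared fields generate $\mathcal A$. Conversely, a unitary vertex operator algebra arises in this way if its smeared fields with disjoint supports commute strongly.

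**(F2)** If $V$ is $C_2$-cofinite, then it is rational and its other irreducible modules have positive weights [DRXZ, Th. 1, Prop. 3]. Moreover $\mathcal A$ is completely rational [OA]. In this case $c\in\mathbb Q$ [DLM], and by [Z], [DJX]

$$e^{-\pi cL/12}\operatorname{Tr}e^{-\frac{2\pi}{L}(L_0-c/24)}=\int e^{-Lh}\,d\mu(h).\tag{3}$$

Here $\mu$ is a positive measure on $\{0\}\cup[\gamma,\infty)$ for some $\gamma>0$, with an atom at $0$.

Let $\nu$ be the conformal vector and $\theta$ the PCT involution. We identify $S^1$ with $\mathbb R\cup\{\infty\}$ and write $v(f)$ for the field of $v$ smeared on the line. It is Hermitian for real $f$ exactly when $\theta v=v$. The self-adjoint generator $T(f)$ of the flow of $f\partial_x$ is a fixed real multiple of $\nu(f)$.

**Lemma 2.1.** *A graded vertex subalgebra $S\subset V$ invariant under $\theta$ and $L_1$ is the vertex operator algebra of a conformal net with central charge at most $c$.*

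*Proof.* By [CKLW, §5.4], $S$ is a unitary vertex operator algebra with central charge at most $c$, and $V=S\oplus S^\perp$ as an $S$-module. The closures of its smeared fields split accordingly, so strong commutativity restricts to $S$. Apply (F1). ∎

A *central current* is a vector $J\in V_1$ with $J_{(0)}=0$. If the central currents span $n$ dimensions, then $n\le c$ and $\mathcal A=\mathcal U^{\otimes n}\otimes\mathcal A^\flat$, where $\mathcal A^\flat$ has no nonzero central currents. We call $\mathcal A$ *elementary* if $V_{\mathcal A^\flat}$ is $C_2$-cofinite.

### §2.2 Discs and annuli

**(F3)** [HT3, §§5–6], [HT4, Th. A, App. A]. A closed disc $D$ has a vacuum Hilbert space $H(D)$ with vacuum $\Omega_D$. Elements of $\mathcal A$ placed on disjoint arcs in $D$, together with vectors of $V$ placed at interior points, define a vector $|\cdots\rangle_D\in H(D)$.

An element on a boundary arc acts by multiplication. Point insertions in the unit disc are given by vertex operators, and changes of local coordinate act through the $L_n$, $n\ge0$. For disjoint discs $D_j\subset D$, which may touch $\partial D$, there is a bounded operator $Y:\bigotimes_jH(D_j)\to H(D)$ that unites the insertions.

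**(F4)** [HT1], [HT2]. Let $D'\subset D$, and let the annulus between them be swept out by complex vector fields $X_s$. After the boundaries are identified, $Y:H(D')\to H(D)$ is, up to a scalar, the time-ordered exponential of the $T(X_s)$. The partial time-ordered exponentials are uniformly bounded.

**Lemma 2.2.** *Let $I\Subset\tilde I$. There are a bounded set $\mathfrak X$ of complex vector fields supported in $\tilde I$ and, for each $\varepsilon>0$, a vector $\Omega_\varepsilon$ with the following property. If $\psi$ is a convex combination of states given by smooth vectors, and $x\in\mathcal A(I)$, then*

$$\psi(x^*x)^{1/2}\le\|x\Omega_\varepsilon\|+\varepsilon\|x\|\sup_{X\in\mathfrak X}\psi\big(T(X)^*T(X)\big)^{1/2}.$$

*Proof.* Push $\partial D$ inwards along a bump supported in $\tilde I$ and positive on $\bar I$. Let $B$ be the time-ordered exponential for the annulus swept out in time $\delta$. By (F4),

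$$\|(1-B)\xi\|\le C\int_0^\delta\|T(X_s)\xi\|\,ds.$$

The annulus contains a disc $D_1$ that has $I$ in its boundary and is disjoint from the inner disc. By (F3), $\|xB\|\le C_\delta\|x\Omega_{D_1}\|$. Write $x=xB+x(1-B)$ and take $\delta$ small. ∎

## §3. Ground states, KMS states and embeddings

### §3.1 Ground states

**Definition 3.1.** A locally normal state on the net $\mathcal A|_{\mathbb R}$ is *regular* if its GNS vector $\Omega$ is in the domain of all products $T(f_1)\cdots T(f_k)$ with $f_j\in C_c^\infty(\mathbb R)$, and the resulting vectors depend continuously on the $f_j$.

We use two permanence properties. First, a locally normal pointwise limit of regular states with uniform seminorm bounds is regular, and the expectations of $T(f)$ converge. Indeed, the bounds apply to products of the difference quotients $(e^{isT(f)}-1)/s$. They pass to the limit, and one then lets the parameters $s$ tend to $0$ one at a time.

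Second, almost every factorial component of a regular ground or KMS state is a regular state of the same kind. Local normality follows from the split property [KLM, App. C]. Regularity follows because a vector-valued distribution on a nuclear space disintegrates.

**Proposition 3.2.** *If $V$ is not $C_2$-cofinite, then $\mathcal A|_{\mathbb R}$ has a regular factorial ground state with positive energy density.*

*Proof.* Choose unit vectors $w\in V_h$ orthogonal to $C_2(V)$, with $h\to\infty$. Since $u_{(j)}b\in C_2(V)$ for $j\le-2$, taking adjoints gives:

$(*)$ The modes of a vector in $V_{\le n}$ lower the weight of $w$ by at most $n$.

In particular $L_nw=0$ for $n\ge3$.

Put $\lambda=\sqrt h$. Identify the upper half plane $D$ with the unit disc by $\zeta=(z-i\lambda)/(z+i\lambda)$, and let $\psi_h$ be the resulting state $\langle w,\cdot\,w\rangle$ on $\mathcal A|_{\mathbb R}$. Fix $I=(-\ell,\ell)$ and put

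$$D_0=\{|z|\le4\ell\},\qquad D_1=\{|z-10\ell i|\le5\ell\}.$$

Fix also a disc $D_2\subset D$ that is disjoint from $D_1$ and coincides with $D$ near $\infty$.

Let $g$ be the contraction $\zeta\mapsto e^{-\tau}\zeta$ taking $z=0$ to $z=10\ell i$. It tends to a translation, so $gD_0\subset D_1$ for large $h$. By (F3), for $x\in\mathcal A(I)$,

$$e^{-\tau(L_0-h)}xw=Y\big(g_*|x\rangle_{D_0}\otimes|w\rangle_{D_2}\big).\tag{4}$$

The operator $Y$ is independent of $h$, and $\|g_*\|\le1$ because $g$ is a Möbius map.

The vectors $|w\rangle_{D_2}$ are bounded. To see this, note that the Riemann map $D_2\to D$ is $z+O(1/z)$ at infinity. In the coordinate $\zeta$, normalized to fix $0$, it is $\zeta+O(1/h)$ on $|\zeta|\le\frac12$. It therefore acts on $w$ as $e^{a_0L_0}e^{a_1L_1+a_2L_2}$ with $a_j=O(1/h)$. On $V_{\le h}$ these three $L_j$ have norm $O(h)$.

The vector $|x\rangle_{D_0}$ comes from a fixed smaller disc having $I$ in its boundary. Its norm is thus at most $C\|x\Omega'\|$ for a fixed smooth vector $\Omega'$. By (4),

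$$|\psi_h(x)|\le C\|x\Omega'\|.\tag{5}$$

It also comes from the concentric disc of half the radius, so its component of weight $n$ is $O(2^{-n})$. In (4) that component acts on $w$ as the field of a vector in $V_{\le n}$. By $(*)$,

$$\|P_{L_0<h-k}\,xw\|\le C_x2^{-k}.\tag{6}$$

By (5), a subsequence of $\psi_h$ converges to a locally normal state $\psi$. The bound (5) extends by differentiation to polynomials in $T$, so $\psi$ is regular.

The rotations $e^{2is(L_0-h)/\lambda}$ fix $w$, and the underlying Möbius maps tend to the translation $\alpha_s$. By (5), $\psi$ is translation invariant, and the spectral measure of $2(L_0-h)/\lambda$ in $xw$ converges to that of $s\mapsto\psi(x^*\alpha_s(x))$. By (6), the limit is supported in $[0,\infty)$. So $\psi$ is a ground state.

Its energy density is $\lim\frac h{2\pi}(2/\lambda)^2=2/\pi$. Hence some regular factorial component has positive energy density. ∎

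### §3.2 The embedding

Let $\mathcal C$ be a Möbius net. A quasi-primary vector $a$ of weight $d\ge1$ defines a covariant vector-valued distribution $a(g)\Omega$. Call a distribution $\xi$ *local* if $\xi(f)\in\overline{\mathcal C(I)_{sa}\Omega}$ for real $f$ supported in $I$. Call $a$ *Hermitian* if $a(\cdot)\Omega$ is local. Hermitian vectors span the quasi-primaries (cf. [FJ]).

**Lemma 3.3.** *Let $\xi$ be a local distribution on $\mathbb R$ covariant under translations, or on $\mathbb R_+$ covariant under dilations. Its component in the Möbius representation generated by a Hermitian $a$ is $a(Df)\Omega$, for a differential operator $D$.*

*Proof.* The distribution $\operatorname{Im}\langle a(g)\Omega,\xi(f)\rangle$ is supported on the diagonal. By covariance it equals $\int g\,D_1f$, where $D_1$ is a differential operator with smooth coefficients.

It vanishes for polynomials $g$ of degree at most $2d-2$, since then $a(g)\Omega=0$. So $D_1$ is divisible on the left by $\partial^{2d-1}$. Now $\operatorname{Im}\langle a(g)\Omega,a(f)\Omega\rangle$ is a nonzero multiple of $\int gf^{(2d-1)}$. The vectors $a(g)\Omega$ with $g$ real are dense in the representation, and the claim follows. ∎

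Let $\psi$ be a regular factorial state on $\mathcal A|_{\mathbb R}$ that is either a ground state or a KMS state at inverse temperature $1$. In the first case put $X=\mathbb R$ and $m(x)=1$. In the second, transport $\psi$ to $X=\mathbb R_+$ by $x=e^{2\pi u}$ and put $m(x)=1/x$. In both cases $\psi$ is invariant under the flow of $m^{-1}\partial_x$. Let $(\pi,H,\Omega)$ be its GNS triple.

**Theorem 3.4.** *There are a strongly additive conformal net $\mathcal C$ on $H$, Hermitian currents $J,K$ of $\mathcal C$, and a vacuum preserving embedding $\iota:\mathcal A|_{\mathbb R}\to\mathcal C|_{\mathbb R}$ such that $\iota(T(f))=T_{\mathcal C}(f)-K(f')$. Moreover:*

1. *$c(\mathcal C)\le c$, with equality if and only if $K=0$. The map $\iota$ induces a graded embedding of vertex algebras $V\to V_{\mathcal C}$ commuting with $\theta$.*
2. *If $K=0$, then $\iota$ makes $\mathcal A$ a subnet of $\mathcal C$, and the energy density of $\psi$ on $X$ is a positive multiple of $\|J\|^2m^2$.*
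3. *If $\mathcal A$ is strongly additive, then $K=0$.*
4. *If $\psi$ is a ground state, then $J$ is central. If also $J=0$, then $\iota=\pi$.*

*Proof.* **Step 1: the net $\mathcal C$.** By the Reeh–Schlieder argument, $\Omega$ is cyclic for each $\pi(\mathcal A(I))$. Put $M_a=\pi(\mathcal A(a,\infty))''$. Then $M_1\subset M_0$ is a standard half-sided modular inclusion, by Borchers' theorem or by the KMS condition.

By [GLW, Cor. 1.9] it defines a strongly additive Möbius net $\mathcal C$ with $\mathcal C(a,\infty)=M_a$ for $a\in X$. This net is irreducible because $\psi$ is factorial. We have $\pi(\mathcal A(I))\subset\mathcal C(I)$, and $\pi$ is covariant under the flow of $m^{-1}\partial_x$. In Steps 2–4 we write $T(f)$ for $\pi(T(f))$.

**Step 2: the vector $T(f)\Omega$.** Let $u$ be the flow parameter. The Virasoro relations and the ground or KMS condition determine the spectral measure of the two-point function of $T$ away from $0$, and its density grows at most cubically. Hence $\|T(fe^{iku})\Omega\|^2=O(|k|^3)$.

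A component $a(Df)\Omega$ contributes the order $|k|^{2(d+\operatorname{ord}D)-1}$, so $d+\operatorname{ord}D\le2$. Covariance fixes the coefficients of $D$ up to constants. Therefore

$$T(f)\Omega=t(f)\Omega-K(f')\Omega+J(mf)\Omega+\psi(T(f))\Omega,\tag{7}$$

with Hermitian quasi-primaries $t$ of weight $2$ and $J,K$ of weight $1$.

Call a distribution $\xi$ *tame on $I$* if for each $k$ there is a continuous seminorm $p$ with the following property. For real $f\in C_c^\infty(I)$ with $p(f)\le1$, and for $r\ge1$, there is a self-adjoint $x_r\in\mathcal C(I)$ with

$$\|x_r\|\le r,\qquad \|\xi(f)-x_r\Omega\|\le r^{-k}.$$

Tameness is preserved by real linear combinations, real differential operators and Möbius maps. By regularity and spectral truncation, $T(\cdot)\Omega$ is tame.

An affine map changes only $m$ and the scalar term in (7). Taking a difference shows that $J$ is tame. A non-affine Möbius map $g$ changes $t(f)-K(f')$ by $\pm K(fg''/g')$. So $K$ is tame, and hence so is $t$. By covariance all three are tame on every interval.

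**Step 3: the fields.** Call an interval *short* if it is at most a quarter of the circle. Let $\mathcal W$ be the space of finite energy vectors $\eta$ for which there are $C,\delta>0$ with

$$\|x\eta\|\le C\|x\Omega\|^\delta\qquad(I\text{ short},\ x\in\mathcal C(I),\ \|x\|\le1).\tag{8}$$

It is rotation invariant, hence graded.

Suppose that $\xi\in H$ and that, for each short $I$, the vectors $z^{L_0}\xi$ satisfy (8) uniformly for $z$ in some half circle. Then all homogeneous components of $\xi$ lie in $\mathcal W$. This follows from the two-constants theorem for the bounded holomorphic function $z\mapsto xz^{L_0}\xi$ on the disc. By locality it applies to $\xi=y\Omega$ for $y$ localized in a short interval. So $\mathcal W$ is dense.

Let $a\in\{t,J,K\}$, let $f$ have short support, and let $\eta\in\mathcal W$. By (8), the limit $a(f)\eta=\lim x_r\eta$ exists for large $k$, at any prescribed polynomial rate, and is independent of the approximants. Partitions of unity extend the definition to all $f$. The operator $a(f)$ is symmetric for real $f$, and it commutes weakly with $\mathcal C(I')$ when $\operatorname{supp}f\subset I$.

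If $x$ is as in (8) and localized away from $f$, then $\|xa(f)\eta\|\le r\|x\eta\|+C/r$. Optimizing in $r$ and applying the two-constants argument shows that the modes of $a$ preserve $\mathcal W$.

Let $a,b\in\{t,J,K\}$ have weights $d,d'$. The matrix elements of $[a(z),b(w)]$ on $\mathcal W$ are distributions supported on the diagonal. Dilating the approximants shows that contracting $f$ by a factor $\varepsilon$ gives $\|a(f_\varepsilon)\eta\|=O(\varepsilon^{1-d})$. The transversal order of the commutator is therefore less than $d+d'$. So $t,J,K$ are mutually local fields on $\mathcal W$.

Matrix elements of their products are then expansions of rational functions. Thus products of smeared fields are defined on $\mathcal W$ by absolutely convergent Fourier series (cf. [RTT]). If such a polynomial $\Pi$ is localized in $I$, it commutes weakly with $\mathcal C(I')$. By the Reeh–Schlieder theorem,

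$$\Pi\Omega=0\quad\text{implies}\quad\Pi=0\text{ on }\mathcal W.\tag{9}$$

**Step 4: commutation relations.** Spectral truncation shows that (7) holds as an operator identity on $\mathcal W$ when $f$ has short support. Take $y\in\pi(\mathcal A(I))$ with $I$ small, and take $f=1/m$ near $I$. Then $e^{isT(f)}$ acts on $y$ as the flow for small $s$.

Differentiate this in a matrix element between $\mathcal W$ and $\Omega$. By locality we may replace $(f,f',mf)$ by the global test functions $(1/m,(1/m)',1)$. The vectors $y\Omega$ are dense, so on $\mathcal W$ the generator of the flow equals

$$t(1/m)-K((1/m)')+J(1).$$

Normalize the modes $t_n$ like those of $T$. Comparing degrees gives $t_{\pm1}=L_{\pm1}$. In degree zero it gives $J_0=K_0$ in the KMS case. In the ground state case it shows that $J_0$ is a multiple of $L_0-t_0$.

By (9), commutation relations can be computed on $\Omega$. Thus $2t_0=[t_1,t_{-1}]=2L_0$, so $J_0=0$ in the ground state case. In both cases $J_0K=0$. It follows that $t$ is a Virasoro field and that $J,K$ are primary currents spanning an abelian current algebra.

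The usual linear energy bounds make their real combinations essentially self-adjoint on $\mathcal W$. Weak commutativity and Haag duality then show that these are affiliated with the local algebras. Hence $\mathcal C$ is a conformal net with $T_{\mathcal C}=t$ (cf. [C, Prop. 3.7]), and (7) is an identity of self-adjoint operators.

**Step 5: the map $\iota$.** On $\mathcal C(I)$, $I\Subset X$, let $\sigma=\operatorname{Ad}e^{iJ(F)}$. Here $F$ equals $\pm x$ or $\pm\log x$ near $I$, with the sign chosen so that $\sigma(t(f))=t(f)-J(mf)$ up to a scalar. Put $\iota=\sigma\pi$. Up to a scalar, $\iota(T(f))=t(f)-K(f')$.

Taking $f$ affine near $I$ shows that $\iota$ is covariant for the representation $\tilde U(g)=U(g)(g')^{-iK(1)}$ of the affine group. Extend $\iota$ to $\mathbb R$ by translations.

The state $\langle\Omega,\iota(\cdot)\Omega\rangle$ is locally normal and dilation invariant, so it is the vacuum state. The scalar therefore vanishes. Let $S$ be the isometry $x\Omega_{\mathcal A}\mapsto\iota(x)\Omega$. Part (4) is now clear.

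**Ad (1).** The statement on $c$ follows from

$$\|T(f)\Omega_{\mathcal A}\|^2=\|t(f)\Omega\|^2+\|K(f')\Omega\|^2.$$

Next we show that $K_0S=0$. For the modular operators of $\mathbb R_+$ we have $S\Delta_{\mathcal A}^{is}=\Delta_{\mathcal C}^{is}e^{is\kappa K(1)}S$, with $\kappa\neq0$ real. If $x$ is localized in $\mathbb R_+$, then

$$\|\Delta_{\mathcal C}^{1/2}Sx\Omega_{\mathcal A}\|=\|x^*\Omega_{\mathcal A}\|=\|\Delta_{\mathcal A}^{1/2}x\Omega_{\mathcal A}\|.$$

Hence $\|e^{-\kappa K(1)/2}S\eta\|=\|\eta\|$ for all $\eta$. Using $\mathbb R_-$ gives the same with the opposite sign. Adding the squares gives $K_0S=0$.

So $S$ intertwines the affine groups. Let $v\in V_d$ be a Hermitian quasi-primary. By Lemma 3.3 and homogeneity, $Sv(f)\Omega_{\mathcal A}=(\iota v)(f)\Omega$ for a unique $\theta$-fixed $\iota v\in(V_{\mathcal C})_d$. Extend this to a linear map commuting with $L_{-1}$.

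Let $f,g$ be supported in disjoint intervals, and let $x_r$ be the polar truncations of $u(f)$. Then

$$Sx_rv(g)\Omega_{\mathcal A}=\iota(x_r)(\iota v)(g)\Omega=(\iota v)(g)\,\iota(x_r)\Omega.$$

By closedness, $Su(f)v(g)\Omega_{\mathcal A}=(\iota u)(f)(\iota v)(g)\Omega$. Analytic continuation and comparison of operator product expansions give $\iota(u_{(n)}v)=(\iota u)_{(n)}\iota v$.

**Ad (2).** Now $\iota$ intertwines the actions of compactly supported diffeomorphisms. These implement Möbius maps locally, so $\iota$ extends to the circle. The energy density of $\psi$ is that of the coherent state $\langle\Omega,\sigma^{-1}(\cdot)\Omega\rangle$.

**Ad (3).** Let $x\in\mathcal C(a,b)$. Then $S^*xS$ commutes with $\mathcal A(-\infty,a)$ and $\mathcal A(b,\infty)$, so it lies in $\mathcal A(a,b)$ by strong additivity. Thus $x\mapsto\iota(S^*xS)$ is a vacuum preserving conditional expectation.

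By Takesaki's theorem, $S$ intertwines the modular groups of all bounded intervals, and hence the Möbius groups. So $ST(f)\Omega_{\mathcal A}$ has no component of lowest weight $1$, and $K=0$. ∎

**Corollary 3.5.** *Suppose $\mathcal A$ is not elementary. There are a conformal net $\mathcal C$ with $c(\mathcal C)\le c$, a graded $\theta$-equivariant embedding $\iota:V\to V_{\mathcal C}$ preserving central currents, and a Hermitian central current $J\in V_{\mathcal C}\setminus\iota V$ with $J_{(1)}\iota\nu=J$. If $c(\mathcal C)=c$, then $\mathcal A$ is a subnet of $\mathcal C$.*

*Proof.* Apply Proposition 3.2 and Theorem 3.4 to $\mathcal A^\flat$, and tensor with $\mathcal U^{\otimes n}$. The ground state is not the vacuum, so $J\neq0$. Since $\mathcal A^\flat$ has no nonzero central currents, $J\notin\iota V$. Finally, $\iota\nu-\nu_{\mathcal C}$ is a multiple of $L_{-1}K$, which $J_{(1)}$ annihilates. ∎

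## §4. The effective central charge

### §4.1 Leading terms

For a finite set $\mathbf a$ of homogeneous vectors in a graded vertex algebra, let $M(\mathbf a;n,m)$ be the span of the monomials

$$a^1_{(-k_1)}\cdots a^j_{(-k_j)}\Omega,\qquad a^i\in\mathbf a,\quad k_i\ge1,$$

of weight at most $n$ and length $j\le m$.

**Definition 4.1.** We write $S\prec S'$ if the following hold.

1. $\dim S_{\le n}\le\dim S'_{\le n}$ for all $n$.
2. For every finite homogeneous $\mathbf a\subset S'$ there are a finite homogeneous $\mathbf u\subset S$ and an integer $D$ with $\dim M(\mathbf u;n+Dm,m)\ge\dim M(\mathbf a;n,m)$ for all $n,m$.

This relation is transitive.

Let $W=V_{\mathcal C}$. For a vertex subalgebra $B\subset W$, not necessarily graded, let $\operatorname{in}B$ be the span of the lowest weight components of its elements. It is a graded subalgebra, $\theta$-invariant if $B$ is. The dimension of $(\operatorname{in}B)_{\le n}$ is that of the projection of $B$ to $W_{\le n}$.

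**Lemma 4.2.** *If $\phi:S\to W$ is an injective homomorphism with $\phi(S_n)\subset W_{\le n}$, then $S\prec\operatorname{in}\phi S$.*

*Proof.* The first condition is immediate. Write each $a\in\mathbf a$ as the lowest component of some $\phi(u_a)$, and let $\mathbf u$ consist of the homogeneous components of the $u_a$. Choose a basis of $M(\mathbf a;n,m)$ consisting of monomials.

Under $\phi$, the same monomials in the $u_a$ have these basis vectors as lowest components. So they are linearly independent. Each factor raises the weight by a bounded extra amount. ∎

**Lemma 4.3.** *For a graded $\theta$-invariant subalgebra $S\subset W$ there is a graded subalgebra $S^\infty\supset S_1$, invariant under $\theta$ and $L_1$, with $S\prec S^\infty$.*

*Proof.* Zhu's change of coordinate [Z] is an operator $R=\exp\sum_{n>0}c_nL_n$, with real $c_n$ and $c_1\ne0$, such that

$$RY(v,z)R^{-1}=Y(e^{zL_0}Rv,e^z-1).$$

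So $R^{-1}$ maps graded subalgebras to subalgebras. Put $S^0=S$ and $S^{j+1}=\operatorname{in}(R^{-1}S^j)$.

We claim that $S^j\prec S^{j+1}$. The proof of Lemma 4.2 applies, except that the lifted monomials are formed with the modes of the transformed fields. Such a mode $u_{[-k]}$ is a combination of the $u_{(i)}$ with $i\ge-k$. Consequently the lifted monomials are combinations of monomials of the same length and no greater weight, in which modes with $i\ge0$ may also occur.

We therefore allow *all integers* $k_i$ in the definition of $M(\mathbf a;n,m)$, here and below. Transitivity and the proof of Lemma 4.2 are unaffected, and the claim follows.

For fixed $n$, the numbers $\dim S^j_{\le i}$ with $i\le n$ are nondecreasing in $j$ and bounded, so they stabilize. Once they do, the projection of $R^{-1}S^j$ to $W_{\le i}$ has the same dimension as its subspace $R^{-1}S^j_{\le i}$, and so equals it.

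Thus $R^{-1}S^j_{\le n}$ is graded. Comparing top components shows that it equals both $S^j_{\le n}$ and $S^{j+1}_{\le n}$. Since $R^{-1}=1-c_1L_1+\cdots$, this space is $L_1$-invariant.

Let $S^\infty$ be the union of the stable spaces. Each finite subset lies in $S^j$ for all large $j$, so $S^\infty$ is a subalgebra and $S\prec S^\infty$. It contains $S_1$ because $R$ fixes $W_1$. ∎

**Theorem 4.4.** *For every conformal net there are a rational number $\tilde c\le c$ and constants $N,C$ such that (2) holds for small $\beta$.*

*Proof.* Suppose $\mathcal A$ is not elementary, and apply Corollary 3.5. Since $J$ is central, $e^{J_{(1)}}$ is an automorphism of $V_{\mathcal C}$. It commutes with $\theta$. Put $S=\operatorname{in}(e^{J_{(1)}}\iota V)$.

We have $e^{J_{(1)}}\iota\nu\in\iota\nu+J+\mathbb C\Omega$. So $S$ contains $J$ as well as the central currents of $V$. By Lemmas 4.2, 4.3 and 2.1, $V\prec V_{\mathcal A'}$ for a conformal net $\mathcal A'$ with $c(\mathcal A')\le c$ and strictly more central currents.

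After at most $c$ steps we obtain $V\prec V_{\mathcal E}$, where $\mathcal E=\mathcal U^{\otimes k}\otimes\mathcal R$ is elementary. Put $\tilde c=k+c(\mathcal R)$. This number is rational and at most $c$. By (3),

$$\chi_{\mathcal A}(\beta)\le\chi_{\mathcal E}(\beta)\asymp\beta^{k/2}e^{\pi^2\tilde c/6\beta}.$$

For the lower bound we count short monomials. By [GN, Prop. 8], $V_{\mathcal R}$ is spanned by monomials in finitely many vectors with $k_1>\dots>k_j>0$. In weight at most $n$ these have length at most $\sqrt{2n}$. By [EL], at least half of the partitions of any integer $i$ have at most $C\sqrt i\log(i+1)$ parts.

Hence, for $n\le n_0$ and $m=\lceil C\sqrt{n_0}\log n_0\rceil$,

$$\dim V_{\le n+Dm}\ge2^{-k}\dim(V_{\mathcal E})_{\le n}.$$

Take $n_0=\lceil C_0\beta^{-2}\rceil$. For large $C_0$, the bound on $\chi_{\mathcal E}(\beta/2)$ shows that the terms $n\le n_0$ give at least half of $\sum_ne^{-\beta n}\dim(V_{\mathcal E})_{\le n}$. Summing gives

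$$\chi_{\mathcal A}(\beta)\ge2^{-k-1}e^{-\beta Dm}\chi_{\mathcal E}(\beta).$$

Since $\beta m=O(\log\beta^{-1})$, this proves (2). ∎

The number $\tilde c$ is monotone under graded embeddings and additive under tensor products.

### §4.2 A criterion for strong additivity

Place $\mathcal A$ on the circle $\mathbb R/L\mathbb Z$, with Hamiltonian $H_L=T(1)=\frac{2\pi}L(L_0-\frac c{24})$. Let $\tau^L_{\mathcal A}$ be the Gibbs state at inverse temperature $1$.

Let $\varphi$ be the *geometric KMS state* on $\mathcal A|_{\mathbb R}$, the pullback of the vacuum under $x=e^{2\pi u}$. Its energy density is $\pi c/12$.

**Lemma 4.5.** *Every limit point of $\tau_{\mathcal A}^L$ as $L\to\infty$ is a regular KMS state with energy density $\pi\tilde c/12$.*

*Proof.* Let $\tau_s$ and $Z_s$ be the Gibbs state and partition function at inverse temperature $s$. Let $f$ be supported in a fixed interval, with mean $\bar f=O(1/L)$. The KMS condition gives

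$$\tau_s(T(f)\Pi)=\tau_s([T(\tilde f),\Pi])+\bar f\,\tau_s(H_L\Pi).$$

Here $\tilde f$ has Fourier coefficients $\hat f(p)/(1-e^{-sp})$ for $p\ne0$. The pole at $p=0$ contributes a primitive of $f-\bar f$. So $\tilde f$ and its derivatives in $u$ and $s$ are bounded by seminorms of $f$, uniformly in $L$.

By induction, $Z_s\tau_s(T(f_1)\cdots T(f_k))$ is a combination of the $(L^{-1}\partial_s)^jZ_s$, $j\le k$, with uniformly bounded coefficients. By Theorem 4.4, $L^{-1}\log Z_s\to\pi\tilde c/12s$. Thus the moments of $H_L/L$ are bounded, and by convexity its mean tends to $\pi\tilde c/12$. In particular all moments of $T$ are uniformly bounded.

Lemma 2.2 now shows that the states $\tau^L_{\mathcal A}$ are uniformly normal on each $\mathcal A(I)$. A limit point is therefore locally normal and regular. The same estimate makes the boundary values of $z\mapsto\tau^L_{\mathcal A}(x\alpha_z(y))$ equicontinuous, so the KMS condition passes to the limit. ∎

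**Theorem 4.6.** *A conformal net is strongly additive if and only if $\tilde c=c$.*

*Proof.* Suppose $\tilde c<c$. By Lemma 4.5 there is a regular factorial KMS state with smaller energy density than $\varphi$. Transported to $\mathbb R_+$, it has negative energy density. By Theorem 3.4(2) and (3), $\mathcal A$ is not strongly additive.

Suppose $\tilde c=c$, and apply Theorem 3.4 to the vacuum state. Then

$$c=\tilde c\le\tilde c(\mathcal C)\le c(\mathcal C)\le c,$$

so $K=0$. By parts (2) and (4), $J=0$ and $\iota=\pi$. Thus $\mathcal A$ is a subnet of $\mathcal C$ for which the vacuum is cyclic. Hence $\mathcal A=\mathcal C$, which is strongly additive. ∎

## §5. Currents and finite index

In this section $\mathcal F$ is a conformal net with $V_{\mathcal F}$ $C_2$-cofinite, and $\mathcal A\subset\mathcal F$ is a subnet. Let $e$ be the projection onto $H_{\mathcal A}$ and $E$ the vacuum preserving conditional expectation.

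By [CLTW], $\varphi$ is the only locally normal KMS state of the completely rational net $\mathcal F$. So Lemma 4.5 gives $\tau^L_{\mathcal F}\to\varphi$.

### §5.1 Reflection positivity

A *word* is a pair $w=(\ell,x)$ with $x\in\mathcal F(I)$ for some $I\Subset(0,\ell)$. Words multiply by concatenation:

$$(\ell,x)(\ell',x')=(\ell+\ell',x\,\alpha_\ell(x')).$$

The word $w^\dagger$ is obtained by the antilinear reflection of $(0,\ell)$. Write $[s]=(s,1)$. On the circle of length $\ell$ define

$$Z_{\mathcal F}(w)=e^{-\pi c\ell/12}\operatorname{Tr}(e^{-H_\ell}x),\qquad Z_{\mathcal A}(w)=e^{-\pi c\ell/12}\operatorname{Tr}(e\,e^{-H_\ell}x).$$

Both functionals are cyclic, by rotation invariance.

**Lemma 5.1.** *For $\mathcal B=\mathcal A$ or $\mathcal F$, and any words $w_1,\dots,w_n$, the matrix $Z_{\mathcal B}(w_i^\dagger w_j)$ is positive semidefinite.*

*Proof.* It suffices to treat $\mathcal A$. Let $M$ be the algebra of $\mathcal F$ for the upper half circle, with modular objects $\Delta,\mathsf J$. Identify $H_{\mathcal F}$ with $L^2(M)$.

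The operators $e$ and $y\mathsf Jy\mathsf J$, $y\in M$, are completely positive. So is $e^{-bL_0}$: it extends $\Delta^{1/4}U(g)\Delta^{-1/4}$, where $g$ is a dilation contracting the half circle towards its midpoint [BDL].

A completely positive trace class operator on the standard space of an Araki–Woods factor has nonnegative trace. Indeed, compress it to the standard spaces of the defining matrix subfactors. Each compression has the form $\xi\mapsto\sum k\xi k^*$, with trace $\sum|\operatorname{Tr}k|^2$.

Write $w_j=(\ell_j,x_j)$. Choose a small $b>0$ and functions $g_j\ge0$, supported inside the upper half circle, with $\int_0^\pi d\vartheta/(b+g_j)=\ell_j$. Let $b_{ij}$ be the sum of $b$, $g_j$ and the reflection of $g_i$.

The coordinate $du=d\vartheta/b_{ij}$ identifies $S^1$ with the circle of length $\ell_i+\ell_j$. It takes the Hamiltonian to $T(b_{ij})$ plus a Schwarzian term, which is a sum of contributions from the two halves. Therefore

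$$Z_{\mathcal A}(w_i^\dagger w_j)=\operatorname{Tr}\big(e\,e^{-T(b_{ij})}\,y_j\mathsf Jy_i\mathsf J\big),$$

where $y_j\in M$ is a positive multiple of the transported $x_j$.

The operator $T(g_j)$ is bounded below [FH], so $k_j=e^{-T(g_j)/r}$ lies in $M$. Up to a common positive factor, $e^{-T(b_{ij})}$ is the trace norm limit of

$$\big(e^{-bL_0/r}\,k_j\mathsf Jk_i\mathsf J\big)^r,\qquad r\to\infty,$$

by [NZ]. Consequently $\sum\bar c_ic_jZ_{\mathcal A}(w_i^\dagger w_j)$ is a limit of traces of completely positive operators on $L^2(M\otimes M_n)$. These are built from $e$, $e^{-bL_0/r}$, $\operatorname{diag}(k_j)$ and $\operatorname{diag}(c_jy_j)$. ∎

**Lemma 5.2.** *Let $(\ell,x)$ be a word with $x\in\mathcal A$ and $0\le x\le1$. Let $L=\ell+3s$. Then*

$$\tau^L_{\mathcal A}(x)\le\frac{Z_{\mathcal A}([s])}{Z_{\mathcal A}([L])}\big(\varphi(x)+2e^{-\gamma s}\big),$$

*where $\gamma$ is the gap in (3) for $\mathcal F$.*

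*Proof.* For the seminorms given by Lemma 5.1, the iterated Schwarz inequality yields

$$\|wv\|_{\mathcal B}\le\|v\|_{\mathcal B}\,\limsup_n\big|Z_{\mathcal B}(v^\dagger(w^\dagger w)^nv)\big|^{1/2n}.\tag{10}$$

Work first in the Hilbert space of $Z_{\mathcal F}$. By (3), (10) and cyclicity, left and right multiplication by a word $(\ell',y)$ have norm at most $\|y\|$.

Left multiplication by $[r]$ is a semigroup $e^{-rN}$. The spectral measure of $N$ in the vector $[r]$ is $e^{-2rh}d\mu(h)$. Every word has the form $[r]v$, and right multiplications commute with $N$. So $N$ has spectrum in $\{0\}\cup[\gamma,\infty)$.

Let $P$ be the projection onto $\ker N$, and put $p=\lim_{r\to\infty}[r]$. The range of $P$ is spanned by the vectors $pv$.

Let $w=(\ell,x)$. Since $\tau_{\mathcal F}^L\to\varphi$ and $\varphi$ is clustering,

$$\langle p,wp\rangle=\|p\|^2\varphi(x),\qquad\|Pwp\|^2=\lim_r\langle p,w^\dagger[r]wp\rangle=\|p\|^2\varphi(x)^2.$$

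Hence $Pwp=\varphi(x)p$, and so $PwP=\varphi(x)P$. Left multiplication by $w'=[s]w[s]$ therefore has norm at most $\varphi(x)+2e^{-\gamma s}$.

The word $(w'^\dagger w')^n[s]$ carries a positive element of $\mathcal A$, which commutes with $e$. On this word, $0\le Z_{\mathcal A}\le Z_{\mathcal F}$. So (10) for $\mathcal A$, with $v=[s/2]$, gives

$$Z_{\mathcal A}(w'[s])=\langle v,w'v\rangle_{\mathcal A}\le Z_{\mathcal A}([s])\big(\varphi(x)+2e^{-\gamma s}\big).$$

The left side equals $Z_{\mathcal A}([L])\,\tau^L_{\mathcal A}(x)$. ∎

### §5.2 Finite index

The commutant of $\mathcal A$ on $H_{\mathcal F}$ preserves the finite-dimensional eigenspaces of $L_0$. So $H_{\mathcal F}$ is a direct sum of irreducible representations of $\mathcal A$. Let $q$ be the projection onto the sum of those of finite index.

Fix a smooth function $g\ge0$ supported in $(0,1)$ with integral $1$. Put $g_s=g(\cdot-s)$ and $f_{a,b}=\int_a^bg_s\,ds$.

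For a Hermitian current $J\ne0$ of $\mathcal F$, let $Q(f)=E(J(f)^2)$. This is the positive self-adjoint operator of the form $\xi\mapsto\|J(f)\xi\|^2$ on $H_{\mathcal A}$. It is affiliated with $\mathcal A(I)$ when $\operatorname{supp}f\subset I$, and it is covariant under diffeomorphisms.

**Lemma 5.3.** *Suppose that $\mathcal A$ is strongly additive and $qJ=0$. Then in the state $\varphi$, $Q(f_{0,\ell})/\ell$ converges in probability to a constant $\kappa>0$.*

*Proof.* Transport everything to $\mathbb R_+$. Then $\varphi$ is the vacuum state and $\alpha_s$ is a dilation. The mean of $Q(f_{0,\ell})$ is $\|J(f_{0,\ell})\Omega\|^2=\kappa\ell+o(\ell)$, by the two-point function of a current. Its variance is

$$\Big\|\iint_{[0,\ell]^2}\xi_{s,t}\,ds\,dt\Big\|^2,\qquad\xi_{s,t}=e\,{:}J(g_s)J(g_t){:}\,\Omega.$$

We must show that this is $o(\ell^2)$.

We first prove that $\|\xi_{0,s}\|\to0$ in Cesàro mean. Let $x$ be the spectral truncation of $J(g)$ at height $r$. Then $\|qx\Omega\|=O(r^{-k})$ for every $k$. In the Connes fusion $H_{\mathcal F}\boxtimes_{\mathcal A}H_{\mathcal F}$ put $\eta=x\Omega\boxtimes\mathsf Jx\Omega$. By the definition of its inner product,

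$$\|\Delta^{1/4}E(x\alpha_s(x))\Omega\|^2=\langle\eta,U_s\eta\rangle.$$

Here $U_s$ is the dilation group of the Möbius representation on the fusion (cf. [G, §2]).

A dilation invariant vector is Möbius invariant, so it generates a vacuum subrepresentation. If irreducible sectors satisfy $\mathrm{id}\prec\rho\rho'\cong\rho'\rho$, then $\rho$ has finite index [L, Th. 4.1]. Hence all invariant vectors lie in the range of $q\boxtimes1$. By the mean ergodic theorem, the Cesàro limit of $\langle\eta,U_s\eta\rangle$ is at most $r^2\|qx\Omega\|^2$. This tends to $0$ as $r\to\infty$.

By Hölder's inequality, $x\alpha_s(x)\Omega\to J(g)J(g_s)\Omega$ as $r\to\infty$, uniformly for $s>1$. Moreover $\varphi(J(g)J(g_s))\to0$ as $s\to\infty$, and $\|(\log\Delta)\xi_{0,s}\|$ is bounded. Cutting off the spectrum of $\log\Delta$ therefore removes the factor $\Delta^{1/4}$, and the Cesàro claim follows.

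Next let $P$ be the translation generator. For $s\le t$, the two-particle wave function shows that $(e^{2\pi s}P)^{\pm1/4}\xi_{s,t}$ is uniformly bounded. Here we use that $e$ commutes with $P$. So for $s\le t$ and $s'\le t'$,

$$|\langle\xi_{s,t},\xi_{s',t'}\rangle|\le Ce^{-\pi|s-s'|/2}.$$

Conjugating $P$ by $x\mapsto-1/x$ gives the same bound with $|t-t'|$. The geometric mean of these two bounds and the Schwarz inequality is

$$|\langle\xi_{s,t},\xi_{s',t'}\rangle|\le C\|\xi_{0,t-s}\|^{1/3}e^{-\pi(|s-s'|+|t-t'|)/6}.$$

The integral of the right side is $o(\ell^2)$. ∎

**Proposition 5.4.** *Suppose $\tilde c(\mathcal A)=c$. If $J$ is a Hermitian current of $\mathcal F$ whose zero mode vanishes on $H_{\mathcal A}$, then $qJ=J$.*

*Proof.* The vector $J'=(1-q)J$ is again a Hermitian current. For $f$ supported in $I$ and $x\in\mathcal A(I')$ we have $(1-q)J(f)x\Omega=J'(f)x\Omega$. Thus $eJ'(f)=eJ(f)(1-q)$ on $V_{\mathcal F}$, and by linearity this holds for all $f$. So the zero mode of $J'$ also vanishes on $H_{\mathcal A}$. It therefore suffices to derive a contradiction from $J\ne0$ and $qJ=0$.

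By Theorem 4.4, $L^{-N}\le Z_{\mathcal A}([L])\le C$ for large $L$. Hence there is a sequence $L\to\infty$ along which

$$Z_{\mathcal A}([L/10])\le C'Z_{\mathcal A}([L]).$$

On $\mathbb R/L\mathbb Z$ the functions $f_1=f_{0,L/3}$ and $f_2=f_{L/3,L}$ add up to $1$. Since $J(1)$ vanishes on $H_{\mathcal A}$, we get $Q(f_1)=Q(f_2)$. So the spectral projections

$$x_1=1_{Q(f_1)\ge\kappa L/2},\qquad x_2=1_{Q(f_2)<\kappa L/2}$$

satisfy $\tau^L_{\mathcal A}(x_1)+\tau^L_{\mathcal A}(x_2)=1$.

Each $x_i$ is localized in an interval of length less than $7L/10$. By Theorem 4.6 and Lemma 5.3, $\varphi(x_i)\to0$. Lemma 5.2 with $s=L/10$ then gives $\tau^L_{\mathcal A}(x_i)\to0$ for both $i$, a contradiction. ∎

## §6. Classification and applications

### §6.1 The main theorem

Call a finite index sector *transparent* if it has trivial monodromy with every finite index sector.

**Lemma 6.1.** *Let $\mathcal A\subset\mathcal C$ be a subnet, and let $J$ be a Hermitian central current of $\mathcal C$. Every finite index sector in the representation of $\mathcal A$ generated by $J$ is transparent.*

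*Proof.* Let $\sigma$ be an irreducible sector of finite index. Localize $\sigma$ and $\bar\sigma$ in intervals with disjoint closures, and let $v:\mathrm{id}\to\sigma\bar\sigma$ be an isometry. It belongs to $\mathcal A(I_+)\cap\mathcal A(I_-)$, where $I_\pm$ join the two intervals on either side.

For a representation $\pi$ put $W(\pi)=\pi_{I_+}(v)^*\pi_{I_-}(v)$. This is the partial trace of the monodromy with $\sigma$ [FRS]. It commutes with $\pi$, and it equals $1$ exactly when that monodromy is trivial.

Shifting the current $J$ by a real constant $\lambda$ gives representations $\pi_\lambda$ of $\mathcal C$ on $H_{\mathcal C}$. They are locally implemented by Weyl operators, so $W(\pi_\lambda)$ is strongly continuous in $\lambda$.

In $\pi_\lambda$, the vector $\Omega$ spans the lowest energy space, and $L_{-1}\Omega$ is a fixed nonzero multiple of $\lambda J$. The operator $W(\pi_\lambda)$ commutes with the Virasoro algebra. So for $\lambda\ne0$, the vectors $\Omega$ and $J$ are eigenvectors of it with the same eigenvalue. Since $W(\pi_0)\Omega=\Omega$, letting $\lambda\to0$ gives $W(\pi_0)J=J$. ∎

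**Theorem 6.2.** *For a conformal net $\mathcal A$ the following are equivalent:*

1. *$\mathcal A$ is strongly additive.*
2. *$\tilde c(\mathcal A)=c(\mathcal A)$.*
3. *$\mathcal A\cong(\mathcal U^{\otimes n}\otimes\mathcal R)^G$, where $\mathcal R$ is completely rational and $G$ is a compact Lie group of automorphisms of the tensor product.*

*In (3) one can take $V_{\mathcal R}$ to be $C_2$-cofinite and rational.*

*Proof.* The equivalence of (1) and (2) is Theorem 4.6. That (3) implies (1) is [X, Th. 2.4]. We prove by induction on the integer part of $c$ that a net with $\tilde c=c$ is a compact Lie group orbifold of an elementary net.

Let $\Sigma(\mathcal A)$ be the set of irreducible transparent sectors of lowest weight $1$. By the spin and statistics theorem [GL], any finite subset $\Sigma_0$ generates a symmetric category of bosonic sectors. Doplicher–Roberts reconstruction gives a conformal net with central charge $c$ that has $\mathcal A$ as a compact orbifold and contains these sectors (cf. [DR2], [Mu, Prop. 3.8], [C, §3]).

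The weight one space of this extension has dimension at least $\dim V_1+|\Sigma_0|$. It is a reductive Lie algebra. Its rank is at most $c$, by Lemma 2.1 applied to the Heisenberg algebra of a Cartan subalgebra. So its dimension is bounded in terms of $c$.

Hence $\Sigma(\mathcal A)$ is finite. Let $\mathcal A^+$ be the extension defined by all of $\Sigma(\mathcal A)$. Automorphisms of $\mathcal A$ preserve this set, so they extend to $\mathcal A^+$ by uniqueness of the reconstruction [DR1]. Also $\tilde c(\mathcal A^+)=c$, so we can repeat the construction.

By the same dimension bound, the tower $\mathcal A\subset\mathcal A^+\subset\mathcal A^{++}\subset\cdots$ stops at a net $\mathcal B$ with $\Sigma(\mathcal B)=\emptyset$ and $\tilde c(\mathcal B)=c$. Let $G$ be the group of automorphisms of $\mathcal B$ fixing $\mathcal A$. The gauge group of every step lifts to $G$. Descending the tower gives $\mathcal B^G=\mathcal A$.

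We claim that $\mathcal B$ is elementary. If not, apply Corollary 3.5 to $\mathcal B$. Since $c=\tilde c(\mathcal B)\le\tilde c(\mathcal C)\le c(\mathcal C)\le c$, we obtain a subnet inclusion $\mathcal B\subset\mathcal C$ and a central current $J$ of $\mathcal C$ outside $V_{\mathcal B}$.

Split off this current, writing $\mathcal C=\mathcal U\otimes\mathcal C'$. Then $\tilde c(\mathcal C')=c(\mathcal C')=c-1$. This is impossible if $c<1$. Otherwise, by induction, $\mathcal C'$ is a subnet of an elementary net $\mathcal U^{\otimes k}\otimes\mathcal R'$. Therefore

$$\mathcal B\subset\mathcal C\subset\mathcal F:=\mathcal A_{SU(2)_1}^{\otimes(k+1)}\otimes\mathcal R'.$$

The algebra $V_{\mathcal F}$ is $C_2$-cofinite, and $J_0$ vanishes on $H_{\mathcal B}$. By Proposition 5.4, the representation of $\mathcal B$ generated by $J$ is a sum of finite index sectors. By Lemma 6.1 they are transparent. Since $J\notin V_{\mathcal B}$, one of them has lowest weight $1$. This contradicts $\Sigma(\mathcal B)=\emptyset$.

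So $\mathcal B=\mathcal U^{\otimes n}\otimes\mathcal R$ is elementary, and $\mathcal R$ is completely rational by (F2). Finally, $V_{\mathcal B}$ is finitely generated. Thus $G$ is a closed subgroup of the unitary group of some $(V_{\mathcal B})_{\le N}$, and hence a compact Lie group. ∎

### §6.2 Applications

Theorems 4.4 and 4.6 give the following. The second part determines exactly which subnets inherit strong additivity.

**Corollary 6.3.**

1. *A strongly additive conformal net has rational central charge.*
2. *Let $\mathcal B$ be a subnet of a strongly additive conformal net $\mathcal A$. If $\mathcal B$ is strongly additive, then $\chi_{\mathcal A}/\chi_{\mathcal B}\le\beta^{-N}$ for some $N$ and small $\beta$. If it is not, then $\chi_{\mathcal A}/\chi_{\mathcal B}\ge e^{\delta/\beta}$ for some $\delta>0$ and small $\beta$.*

At $c=1$, Theorem 6.2 and the rational classification of [GR] remove the spectrum condition from [X, Th. 4.6].

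**Corollary 6.4.** *Every conformal net with $c=1$ belongs to the list of [X, §4.1].*

*Proof.* The Virasoro subnet already has $\tilde c=1$. So $\mathcal A=\mathcal B^G$, with $\mathcal B$ as in the proof of Theorem 6.2.

If $\mathcal B$ has a nonzero current, then it is $\mathcal U$ or a rank one lattice net [X, §4.2.3]. Its automorphism group is $\mathbb Z_2$, $O(2)$ or $SO(3)$, and all the corresponding fixed point nets are in the list.

If $\mathcal B$ has no current, then the tower is trivial. So $\mathcal A=\mathcal B$, and $V_{\mathcal A}$ is unitary, $C_2$-cofinite and rational. By [GR, Th. 3.1] it is one of the known $c=1$ algebras. These satisfy the spectrum condition, and [X, Th. 4.6] applies. ∎
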